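\documentclass[11pt, reqno]{article}
\usepackage[total={6in, 9in}]{geometry}
\usepackage{amsthm,amssymb,amsmath,enumerate,indentfirst}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CON}[THM]{Conjecture}
\newtheorem{CLA}[THM]{Claim}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{The chromatic index of graphs with linear maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\emph{\textbf{Abstract}.}
Let $G$ be a simple graph with $n$ vertices and maximum degree $\Delta$. Chen, Folz and Shan recently proved that, for large $n$, overfull subgraphs are the only obstruction to an edge $\Delta$-coloring when $\Delta$ is at least about $n/4$, and that this fails below their bound. We characterize the chromatic index in the whole range $\Delta\ge\ve n$, for every $\ve>0$. We show that $G$ has an edge $\Delta$-coloring if and only if, for every partition of $V(G)$ into at most $K(\ve)$ parts, the edges can be given $\Delta$ colors so that each color has at most $|P|$ edge ends in each part $P$. An optimal coloring can be found in time $f(\ve)n^{O(1)}$. We deduce that the conclusion of the Overfull Conjecture holds whenever $\Delta\ge \ve n$ and no odd set of between $3$ and $n-2$ vertices is within a constant number of edges of being overfull. We also deduce that the chromatic index of an arbitrary graph can be computed in time $2^{o(n^2)}$.

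\section{Introduction}

Graphs are finite and simple unless we call them multigraphs. Let $G$ be a graph and let $X,Y\subseteq V(G)$, not necessarily disjoint. We write $e_G(X)$ for the number of edges of $G[X]$, and $E_G(X,Y)$ for the set of edges with one end in $X$ and the other in $Y$. The number of \emph{ordered} pairs $(x,y)\in X\times Y$ with $xy\in E(G)$ is $e_G(X,Y)$. The \emph{edge classes} of a partition of $V(G)$ are the sets $E_G(X,Y)$, where $X$ and $Y$ are parts, possibly equal.

A \emph{$k$-labeling} of $G$ is any map from $E(G)$ to the set $[1,k]=\{1,\dots,k\}$ of \emph{colors}. It is \emph{proper at} a vertex if the edges at that vertex have distinct colors, and it is an \emph{edge $k$-coloring} if it is proper everywhere. The least $k$ for which an edge $k$-coloring exists is the chromatic index $\chi'(G)$.

By Vizing's theorem~\cite{Viz}, $\chi'(G)$ equals $\Delta(G)$ or $\Delta(G)+1$, and by Holyer's theorem~\cite{Hol} it is NP-hard to tell which. The simplest reason for the larger value is a \emph{$\Delta(G)$-overfull} subgraph, that is, a subgraph $H$ with more than $\Delta(G)\lfloor |V(H)|/2\rfloor$ edges. Chetwynd and Hilton~\cite{CH} expected this to be the only reason when the maximum degree is large.

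\begin{CON}[Overfull Conjecture]\label{con}
If $G$ has $n$ vertices, $\Delta(G)>n/3$, and $G$ has no $\Delta(G)$-overfull subgraph, then $\chi'(G)=\Delta(G)$.
\end{CON}

The following results are all for large $n$. Regular graphs of degree at least about $n/2$ were treated asymptotically by Perkovi\'c and Reed~\cite{PR} and exactly by Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT}. Graphs of minimum degree at least $(1+\ve)n/2$ were treated by Plantholt and Shan~\cite{PS} for even $n$ and by Shan~\cite{Shan} for odd $n$, in both cases with a polynomial time coloring algorithm. The minimum degree condition was removed by Shan~\cite{Shan2} for $\Delta(G)\ge 13n/14$. Chen, McDonald and Shan~\cite{CMS} reached $\Delta(G)\ge(1+\ve)n/2$ through a theorem on robust expanders. Finally, Chen, Folz and Shan~\cite{CFS} proved the conclusion of the conjecture for $\Delta(G)\ge 2\lfloor (n-1)/8\rfloor$, and for regular graphs with $\Delta(G)\ge2\lfloor n/10\rfloor$. They showed that both bounds are sharp. A version of their paper also treats multigraphs and describes the exceptions in a wider range of degrees.

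A theorem covering all graphs with $\Delta(G)\ge\ve n$ must therefore allow further obstructions. Let $\PP$ be a partition of $V(G)$. A \emph{$\PP$-coloring} of $G$ is a $\Delta(G)$-labeling in which, for every color $c$ and every $P\in\PP$, the edges of color $c$ have at most $|P|$ ends in $P$, counted with multiplicity. Its existence depends only on $\Delta(G)$ and on the sizes of the parts and edge classes. It is an $f$-coloring, in the sense of Hakimi and Kariv~\cite{HK}, of an amalgamation of $G$, in the sense of Hilton~\cite{Hil}.

Every edge $\Delta(G)$-coloring is a $\PP$-coloring for every $\PP$. If $G[X]$ is $\Delta(G)$-overfull, then the partition into $X$ and its complement already has no $\PP$-coloring. Our main result is that a bounded number of parts always suffices.

\begin{THM}\label{thm:1}
For every $\ve>0$ there exists $K$ with the following property. Every graph $G$ on $n$ vertices with $\Delta(G)\ge\ve n$ has a vertex partition $\PP$ into at most $K$ parts such that $\chi'(G)=\Delta(G)$ if and only if $G$ has a $\PP$-coloring. Moreover, a deterministic algorithm finds $\PP$ and an optimal edge coloring of $G$ in time $f(\ve)n^{O(1)}$, where $f$ is computable and the exponent is an absolute constant.
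\end{THM}

By Holyer's theorem, $K$ cannot be independent of $\ve$ unless $\mathrm{NP}=\mathrm{coNP}$, and $f$ cannot be polynomial in $1/\ve$ unless $\mathrm P=\mathrm{NP}$. Our second result says that the further obstructions occur only in graphs with a subgraph that is overfull up to an additive constant.

\begin{THM}\label{thm:2}
For every $\ve>0$ there exists $C$ with the following property. Let $G$ be a graph on $n\ge5$ vertices with maximum degree $\Delta\ge\ve n$. Suppose that
\[
e_G(X)\le \tfrac12\Delta(|X|-1)-C\quad\text{whenever $|X|$ is odd and $3\le |X|\le n-2$.}
\]
Then $\chi'(G)=\Delta$ if and only if $G$ has no $\Delta$-overfull subgraph.
\end{THM}

The hypothesis holds for large graphs of minimum degree at least $(1+\ve)n/2$, since there every cut with at least two vertices on each side has at least $(1+\ve)n-2$ edges. So Theorems~\ref{thm:1} and~\ref{thm:2} contain the main results of~\cite{PS,Shan}. Theorem~\ref{thm:2} also shows that a $\Delta$-regular graph of even order $n\le\Delta/\ve$ has a 1-factorization if all its nontrivial odd cuts have at least $\Delta+2C$ edges. The examples in~\cite{CFS} show that $C=0$ is not possible for $\ve<1/4$.

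Theorem~\ref{thm:1} has a consequence for all graphs. The known exact algorithms for edge coloring take time exponential in the number of edges~\cite{AK}. Whether time $2^{o(n^2)}$ is possible is a well-known question, discussed by Kowalik and Soca{\l}a~\cite{KS}.

\begin{COR}\label{cor}
An optimal edge coloring of any graph on $n$ vertices can be found in time $2^{o(n^2)}$.
\end{COR}

Our constants are very large. In particular, we do not settle Conjecture~\ref{con} for the small orders left open by~\cite{CFS}, and we do not know whether $K$ can be polynomial in $1/\ve$.

Two ideas in the proof come from earlier work. The first is to split the vertices at random, turn the classes of a Vizing coloring into perfect matchings along alternating paths, and finish with K\"onig's theorem~\cite{PR,Vau,PS,Shan}. The second is to separate a dense graph into bipartite and nonbipartite pieces, as in~\cite{KLOS}, and to color the edges outside the pieces first, subject to parity and balance conditions. This is the strategy of~\cite{CFS}, where pendant edges also record missing colors. The prescribed-palette theorem of~\cite{CFS} is the closest relative of our Theorem~\ref{thm:ext}. The difference is that our pieces need only be held together by a large constant times $\Delta$ edges. This leaves $O(\Delta)$ edges outside the pieces, and we show that coloring those is a problem of bounded size. We use no result of~\cite{CFS,CMS}.

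Section~2 collects the tools. In Section~3 we derive Theorem~\ref{thm:1} and Corollary~\ref{cor} from Theorem~\ref{thm:ext}. Theorem~\ref{thm:2} is proved in Section~4, and Theorem~\ref{thm:ext} in Section~5.

\section{Notation and preliminaries}

We write $a\ll b$ when $a>0$ is sufficiently small in terms of $b$. The constants in a hierarchy are chosen from right to left. The expression $a\pm b$ denotes a number between $a-b$ and $a+b$.

\subsection{Results on clusters and matchings}

Let $H$ have maximum degree at most $\Delta$. An \emph{$8$-path} is a path with eight edges. Choosing vertices one at a time gives the following bounds.
\begin{enumerate}[(P1)]
\item An edge of $H$ lies on at most $8\Delta^7$ of the $8$-paths.
\item Of the $8$-paths joining two given vertices, at most $7\Delta^6$ pass through a given third vertex, and at most $8\zeta\Delta^7$ use an edge of a given subgraph of maximum degree at most $\zeta\Delta$.
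\end{enumerate}
A \emph{$\beta$-clustering} of $H$ is a partition of $V(H)$ into \emph{clusters} of size at least $\beta\Delta$ such that any two vertices of the same cluster are joined by at least $\beta\Delta^7$ of the $8$-paths of $H$. The paths may leave the cluster.

\begin{LEM}\label{lem:cluster}
Let $1/\Delta\ll\beta\ll\ve$. Every graph with at most $\Delta/\ve$ vertices and all degrees between $\Delta-2$ and $\Delta$ has a $\beta$-clustering.
\end{LEM}

\begin{proof}
Let $N$ be the order, let $\mathsf A$ be the adjacency matrix divided by $\Delta$, and let $\mathbf 1_u$ be the unit vector of the vertex $u$. Then $\|\mathsf A\|\le1$, $\operatorname{tr}\mathsf A^2\le1/\ve$ and $\|\mathsf A\mathbf 1_u\|\le\Delta^{-1/2}$. Put $\tau=\sqrt\ve/6$. The eigenvectors whose eigenvalues have modulus at least $\tau$ span a space of dimension at most $1/(\ve\tau^2)$. If the projections of $\mathsf A\mathbf 1_u$ and $\mathsf A\mathbf 1_v$ to this space are within distance $\tau\Delta^{-1/2}$, then
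\[
\|\mathsf A^2\mathbf 1_u-\mathsf A^2\mathbf 1_v\|\le3\tau\Delta^{-1/2}\le \tfrac12N^{-1/2}.
\]
Hence a maximal family of vectors $\mathsf A^2\mathbf 1_u$ with pairwise distances above $\frac12N^{-1/2}$ has at most $q=q(\ve)$ members. It yields a partition of the vertices into at most $q$ cells, within each of which these vectors have distances at most $N^{-1/2}$.

Let $u,v$ lie in one cell and let $j\in\{2,3,4\}$. The entries of $\mathsf A^j\mathbf 1_u$ sum to at least $(1-2/\Delta)^j$, so $\|\mathsf A^j\mathbf 1_u\|^2\ge 3/(4N)$, and likewise for $v$. Also $\|\mathsf A^j\mathbf 1_u-\mathsf A^j\mathbf 1_v\|^2\le1/N$. So the inner product of the two vectors is at least $1/(4N)$. Thus $u$ and $v$ are joined by at least $\ve\Delta^{2j-1}/4$ walks of length $2j$.

Call a cell large if it has at least $\Delta/(2q)$ vertices. At most $\Delta^2/2$ walks of length two from a vertex $u$ end outside the large cells, so at least $\Delta^2/(3q)$ end in a single large cell. Add every vertex $u$ outside the large cells to such a cell. Concatenating walks, we see that any two vertices in one of the resulting sets are joined by at least $\ve\Delta^7/(36q^2)$ walks of length eight. Only $O(\Delta^6)$ of these are not paths.
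\end{proof}

A \emph{block system} on a set $V$ is a partition of $V$ into \emph{blocks}, together with an involution $P\mapsto P^*$ on the blocks. A graph on $V$ \emph{respects} the system if each edge joins some block $P$ to $P^*$. A set $U\subseteq V$ is \emph{balanced} if $|U\cap P|=|U\cap P^*|$ for all $P$, and $|U\cap P|$ is even whenever $P=P^*$. The vertex set of a matching that respects the system is balanced.

A graph $R$ that respects the system is \emph{$\lambda$-linked} if, for every block $P$ and all $S\subseteq P$ and $T\subseteq P^*$ with
\[
e_R(S,P^*\setminus T)+e_R(P\setminus S,T)\le\lambda\Delta,
\]
either $|S|+|T|\le\sqrt\Delta$ or $|P\setminus S|+|P^*\setminus T|\le\sqrt\Delta$. This weak form of expansion is enough to repair a bounded number of defects in each of $\Delta$ matchings.

\begin{LEM}\label{lem:repair}
Let $1/\Delta\ll1/\lambda\ll1/M\ll\zeta\ll\alpha,\ve\le1$ and $k\le\Delta$. Let $V$ be a set of at most $\Delta/\ve$ vertices with a block system, and let $U_1,\dots,U_k\subseteq V$ be balanced. Let the graph $R$ and the matchings $N_1,\dots,N_k$ on $V$ be pairwise edge-disjoint and respect the system. Suppose that
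\begin{enumerate}[(i)]
\item $R$ is $\lambda$-linked;
\item for some $d$ with $\alpha\Delta\le d\le\Delta$, all degrees of $R$ lie between $d/2$ and $d$, and $\sum_{v}(d-d_R(v))\le M\Delta$;
\item each of the $2k$ sets $V(N_i),U_i$ omits at most $M$ vertices, and each vertex is omitted by at most $\zeta\Delta$ of these sets.
\end{enumerate}
Then $R\cup\bigcup_i N_i$ contains edge-disjoint matchings $N_1',\dots,N'_k$ with $V(N_i')=U_i$, such that the symmetric difference of $\bigcup_i N_i$ and $\bigcup_i N_i'$ has at most $\lambda\Delta$ edges and maximum degree at most $5\zeta\Delta$.
\end{LEM}

\begin{proof}
Implicit constants may depend on $M,\zeta,\alpha,\ve$, but not on $\lambda$. Put $\ell=15/(\alpha\ve)$.

We treat the sets $U=U_1,\dots,U_k$ in $k$ rounds. In each round we take a matching $N$ from the list that has not yet been taken, and delete its edges that are not contained in $U$. The set $U\setminus V(N)$ is now balanced and has at most $2M$ vertices. We split it into pairs $a,b$ with $a\in P$ and $b\in P^*$ for some block $P$. For each pair in turn we augment $N$ along an alternating $(a,b)$-path of length at most $\ell$ whose new edges are \emph{free}. Here an edge is free if it lies in $R$, but neither in the current matching nor in one finished earlier.

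A vertex is \emph{touched} in a round if an edge at it is added or deleted. It is \emph{tired} if it has been touched in at least $\zeta\Delta$ earlier rounds. Each round changes $O(1)$ edges, so there are always $O(1)$ tired vertices. Only $O(1)$ of the listed matchings join a tired vertex to a vertex outside $U$. In all but the last $O(1)$ rounds we can therefore choose $N$ with no such edge, and we do so. Our paths will have no tired internal vertex. Apart from those last rounds, a tired vertex is then touched only if it is omitted by $U$ or by the chosen matching. By (iii), every vertex is touched in at most $2.5\zeta\Delta$ rounds. This gives both bounds on the symmetric difference. It also shows that every vertex always has at least $d/3$ free edges.

It remains to find the path for a pair $a,b$. Let $V'$ be the set of vertices covered by those edges of the current matching $N$ that have no tired end. Then $|V\setminus V'|=O(1)$. For $y\in V'$, let $y'$ be its partner in $N$.

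We define sets $\emptyset=T_0\subseteq T_1\subseteq\cdots\subseteq P^*\cap V'$, and for each $y\in T_i$ an alternating path $Q_y$ of length at most $2i$ from $a$ to $y'$ that ends with the edge $yy'$. Let $T_1$ consist of all $y\in V'$ with $ay$ free, and let $Q_y=ayy'$. To obtain $T_{i+1}$, add to $T_i$ each $z\in V'\setminus T_i$ for which there is $y\in T_i$ with $y'z$ free and $z\notin V(Q_y)$. Choose one such $y$, and let $Q_z$ be $Q_y$ followed by $z,z'$. This is a path because $V(Q_y)\setminus\{a\}$ is closed under taking partners. Put $S_i=\{y':y\in T_i\}\subseteq P$ and $t_i=|T_i\setminus T_{i-1}|$.

An edge of $R$ from $y'\in S_i$ to a vertex outside $T_{i+1}$ is not free, or ends outside $V'$, or ends on $Q_y$. For $i\le\ell$ there are $O(\Delta)$ such edges in total. By (ii), there is $\eta=O(\Delta)$ such that
\begin{equation}\label{eq:1}
e_R(S',T_{i+1})\ge d|S'|-\eta\qquad\text{for all $S'\subseteq S_i$ and $i\le\ell$.}
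\end{equation}
Since $|V|\le d/(\alpha\ve)$, some $i$ with $1\le i\le 6/(\alpha\ve)+1$ satisfies $t_i+t_{i+1}+t_{i+2}\le d/2$. Applying \eqref{eq:1} to $S_{i-1}$ and to $S_i\setminus S_{i-1}$ gives
\begin{equation}\label{eq:2}
e_R(S_i,T_i)\ge d|T_i|-2\eta-t_it_{i+1}.
\end{equation}
Hence $e_R(V\setminus S_i,T_i)\le2\eta+t_it_{i+1}$. Applying \eqref{eq:1} to $S_{i+1}\setminus S_i$ now gives
\[
dt_{i+1}-\eta\le 2\eta+t_it_{i+1}+t_{i+1}(t_{i+1}+t_{i+2})\le2\eta+dt_{i+1}/2 .
\]
So $t_it_{i+1}\le dt_{i+1}/2\le3\eta$. As $|S_i|=|T_i|$, inequality \eqref{eq:2} yields
\[
e_R(S_i,P^*\setminus T_i)+e_R(P\setminus S_i,T_i)\le10\eta\le\lambda\Delta .
\]
We have $|T_i|\ge d/3-O(1)>\sqrt\Delta$, so $|P\setminus S_i|\le\sqrt\Delta$ by (i). Thus some free edge joins $b$ to a vertex $y'\in S_i$. Since $b$ is uncovered and $b\ne a$, it is not on $Q_y$. Then $Q_y$ followed by $b$ is the required path.
\end{proof}

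\subsection{Results on edge colorings}

\begin{THM}[Vizing~\cite{Viz}, K\"onig~\cite{Kon}, McDiarmid~\cite{McD}]\label{thm:classic}
If $k\ge\Delta(G)+1$, or if $G$ is bipartite and $k\ge\Delta(G)$, then $E(G)$ can be partitioned into $k$ matchings whose sizes differ by at most one.
\end{THM}

The standard proofs find these matchings in polynomial time. The next two lemmas will turn a $\PP$-coloring into an edge coloring of a sparse subgraph. The first spreads the colors evenly over that subgraph.

\begin{LEM}\label{lem:spread}
Let $\Lambda$ be an independent set of leaves of a graph $G$, and let $F\subseteq E(G)$ with $|F|\le m\Delta$. Let $\PP$ be a partition of $V(G)\setminus\Lambda$ into at most $K$ parts, of which at most $q$ are not singletons, where $\Delta>K^2$. Suppose that $G$ has a $\Delta$-labeling in which every color has exactly $|P|$ edge ends in each $P\in\PP$. Then $G$ has such a labeling in which every color appears on at most $2m+2q+3$ edges of $F$.
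\end{LEM}

\begin{proof}
Suppose that a color $c$ exceeds the bound. Fewer than $\Delta/2$ colors appear on more than $2m$ edges of $F$, and fewer than $\Delta/2$ colors appear on an edge joining two singleton parts. Let $c'$ be a color of neither kind.

In each part, pair the edge ends of color $c$ with those of color $c'$. When the parts are contracted, this splits the edges of these two colors into alternating trails, each closed or with both ends in $\Lambda$. If a trail enters a part twice by the same color, changing the pairing at these two passages splits off a closed trail. So we may assume that each trail passes through each part at most twice. Every edge of color $c'$ has an end in $\Lambda$ or in a non-singleton part. Hence a trail has at most $2q+2$ edges of color $c'$, and at most $2q+3$ of color $c$.

Some trail contains more edges of $F$ of color $c$ than of color $c'$. Exchange the two colors on it. This preserves the numbers of ends, lowers the count of $c$ on $F$, and leaves $c'$ within the bound. Repeating the step proves the lemma.
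\end{proof}

\begin{LEM}\label{lem:detach}
For all positive integers $q,m$ there exists $K_0$ with the following property. For every graph $F$ with a vertex partition into at most $q$ parts, one can find a set $S^+$ of at most $K_0$ vertices such that the following holds. Any labeling of $F$ that uses each color at most $m$ times and is proper at all vertices of $S^+$ can be made proper everywhere by permuting the colors on the edges within each edge class.
\end{LEM}

\begin{proof}
There are at most $q^2$ edge classes. Let $t=20mq^2$ and $b_0=0$, and define $s_j=q^2(2b_j+t)$ and $b_{j+1}=2m+4mq^2s_j$. Choose $j\le q^2$ such that no class has matching number in $(b_j,b_{j+1}]$, and put $s=s_j$. Call a class \emph{poor} if its matching number is at most $b_j$, and \emph{rich} otherwise.

Let $S$ consist of the vertices of a maximum matching of each poor class and the $t$ vertices of largest degree in each rich class. Then $|S|\le s$, and every edge of $F-S$ lies in a rich class. For a rich class $E$, let $a_E$ be the largest degree in $E$ of a vertex outside $S$. We claim that
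\begin{equation}\label{eq:3}
\text{more than $2m(s+q^2a_E)$ edges of $E$ avoid any given set of at most $2m$ vertices.}
\end{equation}
If $a_E\le s$, a maximum matching of $E$ contains more than $4mq^2s$ such edges. If $a_E>s$, then $a_E>4m$, and the $t$ vertices of largest degree are incident with at least $(t-2m)(a_E-2m)/2>4mq^2a_E$ such edges. This proves \eqref{eq:3}.

For $u\in S$ and a part $Y$, call $E_F(\{u\},Y\setminus S)$ a \emph{star}. Let $S^+$ consist of $S$ and the vertices of all stars with at most $2m+s$ edges. Its size is bounded in terms of $q$ and $m$. Now take a labeling as in the statement.

We first remove the conflicts among the edges meeting $S$. Suppose that $uv$, with $u\in S$, has the same color $c$ as another edge from $v$ to $S$. Then $v\notin S^+$, so the star containing $uv$ has more than $2m+s$ edges, all of distinct colors. Choose an edge $uw$ of this star such that $c$ does not appear at $w$ and the color of $uw$ appears on no edge from $v$ to $S$. Exchange the colors of $uv$ and $uw$. This removes a conflict among the edges meeting $S$ and creates no new one among them. Repeat until there is none, and declare these edges \emph{settled}.

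Now settle the edges of $F-S$ one at a time, class by class in nondecreasing order of $a_E$. Let $e\in E$ be the next edge and let $c$ be its color. At most $2(s+q^2a_E)$ settled edges are adjacent to $e$, and their colors appear on at most $2m(s+q^2a_E)$ edges. By \eqref{eq:3}, some $e'\in E$ has none of these colors and avoids all ends of edges of color $c$. Exchange the colors of $e$ and $e'$. Then $e'$ conflicts with no edge at all, and $e$ conflicts with no settled edge. So the settled edges remain properly colored when $e$ joins them.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}

The components of a graph $H$ define its \emph{natural} block system. The vertex set of a nonbipartite component is a block $P$ with $P^*=P$, and the two sides of a bipartite component are blocks $P$ and $P^*$. In a clustering of $H$, each cluster lies in one block. We postpone the proof of the next theorem to Section~5.

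\begin{THM}\label{thm:ext}
Let $1/\Delta\ll1/L\ll1/m,\beta,\ve$. Let $H$ and $F$ be edge-disjoint graphs, where $F$ may have vertices outside $H$. Suppose that
\begin{enumerate}[(a)]
\item $|V(H)|\le\Delta/\ve$, $\delta(H)\ge0.9\Delta$, and $d_H(v)+d_F(v)=\Delta$ for all $v\in V(H)$;
\item $H$ has a $\beta$-clustering in which every nonempty edge class has at least $L\Delta$ edges;
\item $F$ has an edge $\Delta$-coloring using each color at most $m$ times such that, for every color $c$, the set $U_c$ of vertices of $H$ missing $c$ is balanced in the natural block system of $H$.
\end{enumerate}
Then $H\cup F$ has an edge $\Delta$-coloring.
\end{THM}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Write $\Delta=\Delta(G)$. If $\Delta$ is bounded in terms of $\ve$, then so is $n$, and we use the partition into singletons. So let $\Delta$ be large. We construct $\PP$ and show that a $\PP$-coloring yields an edge $\Delta$-coloring. The converse is immediate.

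\medskip\noindent\textbf{The dense part.}
Let $Z$ be a cyclically ordered set of $4n$ new vertices. Going around $Z$ repeatedly, join each $v\in V(G)$ in turn to the next $\Delta-d_G(v)$ vertices of $Z$. Every vertex of $Z$ receives $a$ or $a+1$ edges, for some $a\le\Delta/4$. Join two vertices of $Z$ if their cyclic distance is at most $\lfloor(\Delta-a-1)/2\rfloor$. The resulting graph $G^+$ has at most $5\Delta/\ve$ vertices and all degrees between $\Delta-2$ and $\Delta$. By Lemma~\ref{lem:cluster}, it has a $2\beta$-clustering $\XX$ with at most $q$ clusters, where $\beta\le1/2$ and $q$ depend only on $\ve$.

Fix integers $1=L_0<L_1<\dots<L_{q^2+1}$, each sufficiently large in terms of its predecessor and $\ve$. For some $j\le q^2$, no edge class of $\XX$ has size in $(L_j\Delta,L_{j+1}\Delta]$. Call an edge \emph{light} if its class has at most $L_j\Delta$ edges. In the rest of this proof, implicit constants depend only on $\ve$ and $L_j$.

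Let $W$ be the set of vertices incident with at least $\beta\Delta/10$ light edges, so $|W|=O(1)$. Obtain $H_0$ from $G^+-W$ by deleting all light edges. At most $m_0\Delta$ edges of $G^+$ lie outside $H_0$, for an integer $m_0=O(1)$. By (P2), the sets $X\setminus W$ with $X\in\XX$ form a $\beta$-clustering of $H_0$. Its nonempty edge classes have at least $L_{j+1}\Delta/2$ edges, and $\delta(H_0)\ge0.9\Delta$. These statements remain true if a matching is deleted from $H_0$, and such a deletion therefore does not change the natural block system.

Any $\lceil\Delta/3\rceil$ consecutive vertices of $Z$ form a clique in $G^+$. Any two of them outside $W$ have a common neighbor in $H_0$ within this clique, because each has lost at most $\Delta/10$ edges. Hence $Z\setminus W$ lies in a single nonbipartite component of $H_0$. Call its vertex set $Q$.

\medskip\noindent\textbf{The partition.}
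Obtain $\widehat G$ from $G$ by attaching $\Delta-d_G(v)$ new leaves to each vertex $v$, and let $\Lambda$ be the set of new leaves. The pendant edges added at $v$ correspond to the edges of $G^+$ from $v$ to $Z$. Let $F_0$ be the spanning subgraph of $\widehat G$ formed by the edges that do not correspond to edges of $H_0$. It has at most $m_0\Delta$ edges.

Let $\XX'$ be the partition of $V(\widehat G)$ into $\Lambda$, $W\cap V(G)$, and the sets $(X\cap V(G))\setminus W$ with $X\in\XX$, omitting empty sets. Apply Lemma~\ref{lem:detach} to $F_0$ and $\XX'$, with $m_1=2m_0+2(q+1)+3$ in the role of $m$, to obtain $S^+$. Let $\PP$ be obtained from $\XX'\setminus\{\Lambda\}$ by making each vertex of $S^+\cap V(G)$ a singleton part. The number of parts is bounded in terms of $\ve$, and at most $q+1$ of them are not singletons.

\medskip\noindent\textbf{The coloring.}
Suppose that $G$ has a $\PP$-coloring. Each $P\in\PP$ contains exactly $\Delta|P|$ edge ends of $\widehat G$. So we can label the new pendant edges in such a way that every color has exactly $|P|$ ends in each $P\in\PP$. By Lemma~\ref{lem:spread}, we may assume that this labeling $\psi$ uses each color at most $m_1$ times on $F_0$. It is proper at the vertices of $S^+$. Lemma~\ref{lem:detach} gives an edge $\Delta$-coloring $\varphi$ of $F_0$ in which each color has as many ends in each part of $\XX'$ as it has under the restriction of $\psi$ to $F_0$.

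Let $P\ne Q$ be a block of $H_0$. It is a union of parts of $\XX'$, and hence of $\PP$. The number of its vertices missing a color $c$ under $\varphi$ therefore equals the number of ends in $P$ of edges $e\in E(H_0)$ with $\psi(e)=c$. These edges join $P$ to $P^*$. So the balance condition holds at every block other than $Q$.

Attach $\Delta-d_{H_0}(z)$ new leaves to each $z\in Z\setminus W$. Color these $O(\Delta)$ edges vertex by vertex, running cyclically through $[1,\Delta]$. The coloring is still proper and uses each color $O(1)$ times. Each vertex $v$ of $H_0$ now misses exactly $d_{H_0}(v)$ colors. Since $\sum_{v\in Q}d_{H_0}(v)$ is even, the colors missing at an odd number of vertices of $Q$ can be split into pairs.

For each pair $c,c'$, choose an edge $zz'$ of $H_0[Z\setminus W]$, disjoint from those chosen before, such that $z$ misses $c$ and $z'$ misses $c'$. This is possible because that graph has at least $1.2n\Delta$ edges and at most $\Delta+O(1)$ vertices must be avoided. Delete $zz'$, and attach new pendant edges of color $c$ at $z$ and of color $c'$ at $z'$.

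Let $H$ be what remains of $H_0$, and let $F$ consist of all colored edges. They satisfy the hypotheses of Theorem~\ref{thm:ext} with $m=O(1)$, $L=L_{j+1}/2$, and $\ve/5$ in place of $\ve$. As $G\subseteq H\cup F$, we get $\chi'(G)=\Delta$.

\medskip\noindent\textbf{The algorithm.}
A $\PP$-coloring amounts to nonnegative integers $z_{c,E}$ and $y_{c,P}$, indexed by colors $c$, edge classes $E$ and parts $P$, with
\[
\sum_c z_{c,E}=|E|\qquad\text{and}\qquad \sum_E a_{P,E}\,z_{c,E}+y_{c,P}=|P|.
\]
Here $a_{P,E}\in\{0,1,2\}$ is the number of ends that an edge of $E$ has in $P$. This is a $\Delta$-fold integer program whose defining matrices depend only on $|\PP|$. Hemmecke, Onn and Romanchuk~\cite{HOR} solve such programs in time $O(\Delta^3)$ times the input length, with a constant computable from those matrices.

If there is no solution, Theorem~\ref{thm:classic} gives an optimal coloring with $\Delta+1$ colors. Otherwise we follow the proof above. All its constants are computable from $\ve$. The proofs in Section~2 use only greedy choices, maximum matchings, breadth-first searches, and polynomially many exchanges. The proof of Theorem~\ref{thm:ext} also runs in polynomial time with an absolute exponent, as we note at its end.
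\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We may assume that $G$ has an edge. Run two algorithms in parallel: that of Theorem~\ref{thm:1} with $\ve=1/\lceil n/\Delta(G)\rceil$, and dynamic programming over edge subsets, which takes time $3^{|E(G)|}n^{O(1)}$. Fix any positive integer $j$. If $\Delta(G)\ge n/j$, the first takes polynomial time. Otherwise the second takes time at most $3^{n^2/(2j)}n^{O(1)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}

For a vector $x$ indexed by edges and an edge set $I$, let $x(I)=\sum_{e\in I}x_e$. The \emph{degree} of $x$ at a vertex is its sum over the incident edges, with loops counted twice. The set of edges leaving a vertex set $U$ is $\partial U$. We need two results from matching theory.

\begin{THM}[Edmonds and Johnson; see {\cite[Chapter 32]{Sch}}]\label{thm:EJ}
Let $J$ be a graph with loops allowed, and let $b$ and $u$ be nonnegative integer vectors on $V(J)$ and $E(J)$. Suppose that $0\le x\le u$, that $x$ has degrees $b$, and that
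\[
x(\partial U\setminus I)+u(I)-x(I)\ge1\quad\text{whenever $U\subseteq V(J)$, $I\subseteq\partial U$, and $b(U)+u(I)$ is odd.}
\]
Then $x$ is a convex combination of integer vectors $z$ with $0\le z\le u$ and degrees $b$.
\end{THM}

A vertex set $U$ of a graph $\Gamma$ is \emph{tight} if $3\le|U|\le|V(\Gamma)|-3$ and every perfect matching has exactly one edge in $\partial U$.

\begin{THM}[Lov\'asz~\cite{Lov}]\label{thm:Lov}
Let $\Gamma$ be a connected graph, other than the Petersen graph, which has no tight set and in which every edge lies in a perfect matching. Then every integer vector on $E(\Gamma)$ with the same degree at all vertices is an integer linear combination of perfect matchings.
\end{THM}

Let $V$ be a set of even size greater than $10$, and let $\PP$ be a partition of $V$ with no part of size two. Let $J$ be the complete graph on $\PP$ with a loop at each non-singleton part. We identify sets of parts with their unions. A \emph{pattern} is a nonnegative integer vector on $E(J)$ with degree $|P|$ at every part $P$.

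Let $w$ be a nonnegative integer vector on $E(J)$ with degree $\Delta|P|$ at every $P$. Call $(w,\Delta)$ \emph{$C$-robust} if $\Delta\ge C$ and every union of parts $U\notin\{\emptyset,V\}$ satisfies
\[
w(\partial U)\ge C,\qquad\text{and also}\quad w(\partial U)\ge\Delta+C\ \text{ if $|U|$ is odd and $3\le|U|\le|V|-3$.}
\]

\begin{LEM}\label{lem:pattern}
For every $k$ there exists $C$ such that, if $|\PP|\le k$ and $(w,\Delta)$ is $C$-robust, then $w$ is a sum of $\Delta$ patterns.
\end{LEM}

\begin{proof}
Distances are in the $\ell_1$-norm. By Gordan's lemma applied in each orthant, there is a finite set $\mathcal G$ of nonzero integer vectors with all degrees zero (a Graver basis) such that every integer vector with all degrees zero is a sum of members of $\mathcal G$ that agree with it in sign wherever they are nonzero. There are finitely many possible $J$, so we can fix $D=D(k)\ge1$ with $\sum_{g\in\mathcal G}\|g\|_1\le D$. We establish three facts.

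\smallskip
\emph{(a) If $(w,\Delta)$ is $2$-robust, then $w/\Delta$ is a convex combination of patterns $z\le w$ within distance $D$ of $w/\Delta$.}

Apply Theorem~\ref{thm:EJ} with $u=w$ and $x=w/\Delta$. Its condition holds when $w(I)=0$ because odd unions have $w(\partial U)\ge\Delta$. It holds when $w(I)=1$ because $w(\partial U)\ge2$, and when $w(I)\ge2$ because $\Delta\ge2$. Among the resulting convex combinations, take one that minimizes the mean of $\|z\|_2^2$. Let $z,z'$ occur in it, and write $z-z'$ as a sum of members of $\mathcal G$ as above. If some $g$ occurs twice, then $z-g$ and $z'+g$ are patterns below $w$ with a smaller sum of squared norms, contrary to minimality. So $\|z-z'\|_1\le D$, which gives (a).

\smallskip
\emph{(b) Let $C$ be large in terms of $k,j,C'$, and let $(w,\Delta)$ be $C$-robust. Suppose that $w'\ge0$ is obtained from $w$ by subtracting $i\le j$ patterns within distance $2D$ of $w/\Delta$. Then $(w',\Delta-i)$ is $C'$-robust, and $w'/(\Delta-i)$ is within distance $1$ of $w/\Delta$.}

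This holds because $w'$ is within distance $2Dj$ of $(1-i/\Delta)w$.

\smallskip
\emph{(c) Let $(w,\Delta)$ be $2$-robust, and let $\ZZ$ be the set of patterns within distance $2D$ of $w/\Delta$ that vanish wherever $w$ does. Then $(w,\Delta)$ lies in the lattice generated by the vectors $(z,1)$ with $z\in\ZZ$.}

Let $\Gamma$ be the graph on $V$ in which distinct vertices $u\in P$ and $v\in P'$ are adjacent when $w_{PP'}>0$. It is connected, and every permutation within a part is an automorphism. Counting the edges of a perfect matching in each edge class gives a pattern that vanishes wherever $w$ does, and all such patterns arise in this way. By (a) and symmetry, every edge of $\Gamma$ lies in a perfect matching.

Suppose that $U$ is tight. If $U$ is a union of parts, then (a) gives $w(\partial U)=\Delta$, a contradiction. Otherwise, after complementing $U$ if necessary, some part contains distinct vertices $u,u''\in U$ and $u'\notin U$. If an edge of $\partial U$ avoids $u$ and $u'$, take a perfect matching containing it. Transposing $u$ and $u'$ gives a perfect matching with three edges in $\partial U$. So every edge of $\partial U$ meets $\{u,u'\}$. Then $u''$ has no neighbor in the nonempty set $V\setminus(U\cup\{u'\})$, and hence neither has $u$ or $u'$. This contradicts connectivity. Thus Theorem~\ref{thm:Lov} applies to $\Gamma$.

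Place each nonzero entry of $w$ on one edge of the corresponding edge class of $\Gamma$. Two vertices $u,u'$ in the same part have a common neighbor $v$, and we may move integer weight from $uv$ to $u'v$. In this way we obtain an integer vector on $E(\Gamma)$ with class sums $w$ and all degrees $\Delta$. By Theorem~\ref{thm:Lov}, $(w,\Delta)$ is an integer combination of vectors $(z,1)$, where the patterns $z$ vanish wherever $w$ does. Fix a pattern $z_0$ given by (a), and write $z-z_0=\sum_i g_i$ with $g_i\in\mathcal G$ as above. Then $z_0$ and all $z_0+g_i$ lie in $\ZZ$, so $(z,1)$ lies in the stated lattice. This proves (c).

\smallskip
Next, there is an integer $h=h(k)$ with the following property. If a vector of the lattice in (c) can be written as $\sum_{z\in\ZZ}\mu_z(z,1)$ with real $\mu_z\ge h$, then it is a nonnegative integer combination of the $(z,1)$. Indeed, subtracting $\sum\lfloor\mu_z\rfloor(z,1)$ leaves one of finitely many lattice points. Fix an integer representation of each, and let $h$ bound the absolute values of all their coefficients. Translating $\ZZ$ by an integer vector does not affect this argument. Up to such translations there are finitely many possible sets $\ZZ$, so both $h$ and $|\ZZ|$ are bounded in terms of $k$. Choose $N=N(k)\ge4Dh|\ZZ|$.

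We now use induction on the number of nonzero entries of $w$, allowing $C$ to increase with this number. There is no robust pair with $w=0$. Suppose that $0<w_e<N$ for some $e$. By (a), we can subtract a pattern $z\le w$ within distance $D$ of $w/\Delta$ that has $z_e>0$. By (b), we can repeat this until, after fewer than $N$ steps, the entry at $e$ vanishes and the induction hypothesis applies.

So assume that all nonzero entries of $w$ are at least $N$. For $\Delta\ge2h|\ZZ|$, the vector $w'=w-h\sum_{z\in\ZZ}z$ is then nonnegative. By (b) and (a), $(w',\Delta-h|\ZZ|)$ is a nonnegative real combination of the $(z,1)$ with $z\in\ZZ$. By (c) and the choice of $h$, the vector $(w,\Delta)$ is a nonnegative integer combination of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $C$ be large, and suppose that $G$ has no $\Delta$-overfull subgraph. Put $\df(X)=\Delta|X|-2e_G(X)$. The hypothesis says that $\df(X)\ge\Delta+2C$ for odd $X$ with $3\le|X|\le n-2$. In particular $n>\Delta\ge C$. Adding a vertex to a set increases $\df$ by at most $\Delta$, so $\df(Y)\ge2C$ for even $Y$ with $2\le|Y|\le n-3$. Hence, if $n$ is odd, adding an isolated vertex preserves the hypotheses, with $\ve/2$ in place of $\ve$. We may thus assume that $n$ is even.

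Take $\PP$ from Theorem~\ref{thm:1}, and split its parts of size two into singletons. It suffices to find a $\PP$-coloring for this finer partition. Write $V=V(G)$ and $\df(v)=\Delta-d_G(v)$. The number $\df(V)=\sum_v\df(v)$ is even. For every $v$, since $G-v$ is not $\Delta$-overfull,
\[
\df(V)-2\df(v)=\df(V\setminus\{v\})-\Delta\ge0 .
\]

\noindent\textbf{Case 1. $\df(V)-2\df(v)\le C$ for some $v$.}

The numbers $\df(u)$ have an even sum, and none exceeds the sum of the others. By Hakimi's theorem~\cite{Hak}, they are the degrees of a loopless multigraph on $V$. Adding it to $G$ gives a $\Delta$-regular multigraph in which at most $C/2$ new edges avoid $v$. In this multigraph, $|\partial U|\ge\df(U)-C$ whenever $v\notin U$. So every odd $U$ with $3\le|U|\le n-3$ has $|\partial U|\ge\Delta+C$. Adding a vertex to the smaller side of an even cut shows that every cut has at least $C$ edges. Let $w$ record the sizes of the edge classes of this multigraph.

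\medskip\noindent\textbf{Case 2. $\df(V)-2\df(v)>C$ for all $v$.}

Now $\df(U)\ge\Delta+C$ for all odd $U\subseteq V$ with $|U|\ge3$, and $\df(U)\ge C$ for all nonempty $U\subseteq V$. Add a new part $Z$ of size $n$. Let $w$ record the sizes of the edge classes of $G$, together with $w_{PZ}=\sum_{v\in P}\df(v)$ and $w_{ZZ}=|E(G)|$. Then $w$ has the required degrees, and $w(\partial U)=\df(U)$ for every union of parts $U\subseteq V$.

\medskip
In both cases $(w,\Delta)$ is $C$-robust. By Lemma~\ref{lem:pattern}, $w$ is a sum of $\Delta$ patterns. Distributing the colors over each edge class according to these patterns, and ignoring everything outside $G$, gives a $\PP$-coloring of $G$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ext}}

There are at most $q=\lfloor1/(\beta\ve)\rfloor$ clusters. Choose rational constants, with $\lambda_1$ an integer, such that
\[
\frac1L\ll\frac1{\lambda_2}\ll\frac1{M_2}\ll\frac1{\lambda_1}\ll\frac1{M_1}\ll\theta\ll\sigma\ll\beta'\ll\gamma\ll\frac1m,\beta,\ve .
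\]
Put $r=\lfloor\gamma\Delta\rfloor$ and $s=\lfloor\sigma\Delta\rfloor$. Constants in $O(\cdot)$ depend only on the parameters to the right of $\theta$. Those in $O_\theta(\cdot)$ may also depend on $\theta$.

Blocks and components always refer to the original graph $H$. To \emph{color} an edge of $H$ means to give it a color missing at both ends and to transfer it from $H$ to $F$. The sets $U_c$ are updated accordingly. They remain balanced, and each vertex $v$ of $H$ always lies in exactly $d_H(v)$ of them.

The proof has six steps. In Step~1 we split the vertices into sets $A,B$ and find a set $C_0$ of colors used only between $A$ and $B$. Step~2 makes $H$ almost regular. Step~3 reserves an almost regular, well-connected subgraph between $A$ and $B$. In Steps~4 and~5 we use it to make every color outside $C_0$ present at all vertices of $H$, and to color all edges inside $A$ or $B$. Step~6 applies K\"onig's theorem to what remains. This last step may recolor edges of $F$.

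\begin{center}Step 1: Splitting the vertices\end{center}

Given a partition $\{A,B\}$ of $V(H\cup F)$, call an edge \emph{crossing} if it joins $A$ to $B$. The sets $X\cap A$ and $X\cap B$, for clusters $X$, are \emph{halves}. For a block $P$ and a color $c$, let
\[
b_P(c)=|U_c\cap P\cap A|-|U_c\cap P^*\cap B|.
\]
Since $U_c$ is balanced, $b_P(c)=b_{P^*}(c)$, and this number is even if $P=P^*$. We shall choose $\{A,B\}$ and \emph{mark} some edges of $H$ so that the following hold.
\begin{enumerate}
\item[(A1)] Each $v\in V(H)$ has $d_H(v)/2\pm\theta\Delta$ crossing edges in $H$, of which $\gamma d_H(v)/2\pm\theta\Delta$ are marked.
\item[(A2)] For all clusters $X,Y$, the set $E_H(X\cap A,Y\cap B)$ has $(1/4\pm\theta)e_H(X,Y)$ edges, of which $(\gamma/4\pm\theta)e_H(X,Y)$ are marked.
\item[(A3)] Any two vertices in the same half are joined by at least $3\beta'\Delta^7$ of the $8$-paths of $H$ with all edges crossing and marked, and by at least $3\beta'\Delta^7$ with all edges crossing and unmarked.
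\item[(A4)] The two halves of each cluster differ in size by $O(1)$, and $b_P(c)=O(1)$ for all $P,c$.
\item[(A5)] There is a set $C_0$ of $2r$ colors such that, for $c\in C_0$, all edges of color $c$ are crossing and $b_P(c)=0$ for all $P$.
\end{enumerate}

Split each cluster into pairs, leaving at most one vertex. For each pair, a fair coin decides which vertex goes to $A$ and which to $B$. Every other vertex of $H\cup F$ is placed by its own fair coin. Each edge of $H$ is marked with probability $\gamma$, by a further coin. All coins are independent.

Let $Y$ be a sum of at most $h$ indicator variables, each depending on at most $15$ coins, where each coin affects at most $D\le h$ of them. In the expansion of $\mathbb E(Y-\mathbb EY)^6$, a term vanishes if one of its factors is independent of the other five. Hence
\begin{equation}\label{eq:4}
\mathbb E\left(\frac{Y-\mathbb EY}{\theta h/2}\right)^6=O_\theta\big((D/h)^3\big).
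\end{equation}
We use the following variables $Y$.
\begin{itemize}
\item For each vertex of $H$, the numbers of its edges and of its marked edges to $A$, and the same for $B$. Here $h=\Delta$ and $D=2$.
\item For each ordered pair of clusters with a nonempty edge class, the two counts in (A2). Here $h\ge L\Delta$ is the number of ordered adjacent pairs between the clusters, and $D=4\Delta$. The means are $h/4+O(\Delta)$ and $\gamma h/4+O(\Delta)$.
\item For each two vertices of a cluster, the number of $8$-paths between them whose internal vertices alternate between $A$ and $B$ in a specified one of the two ways and whose edges are all marked; and the same with all edges unmarked. Here $h=\Delta^7$ and $D=O(\Delta^6)$. Only $O(\Delta^6)$ of the paths contain both vertices of a pair internally, so each mean is at least $4\beta'\Delta^7$.
\end{itemize}
Let $\Phi$ be the sum of the sixth powers in \eqref{eq:4} over all these variables. Then $\mathbb E\Phi=O_\theta(\Delta^{-1}+L^{-3})\le2^{-m-1}$.

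Let $\Psi$ be the proportion of colors all of whose edges are crossing. A color class and the chosen pairs are two matchings, so their union is bipartite. The requirement that the color class be crossing is thus a consistent system of at most $m$ linear equations modulo two. Hence $\mathbb E\Psi\ge2^{-m}$. Fix an outcome with $\Psi-\Phi\ge2^{-m-1}$. Then $\Phi<1$, so every variable is within $\theta h/2$ of its mean, and $\Psi\ge2^{-m-1}$.

At this point $|b_P(c)|\le2m+q$ for all $P,c$. So $3r$ of the colors counted by $\Psi$ have the same vector $(b_P(c))_P$. For each component choose a block $P$ in it, and move $O(1)$ vertices of $P$ from one side to the other so as to make this common value zero. This is possible because moving a vertex of $U_c\cap P$ changes $b_P(c)$ by one, or by two if $P=P^*$. As $P\cap A$ and $P\cap B$ have at least $0.4\Delta$ vertices each, we can move vertices of degree at most $10m$ in $F$. Discarding the $O(1)$ colors present at them leaves enough colors for $C_0$. The moves change each variable by $O(D)$, so (A1)--(A5) hold.

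\begin{center}Step 2: Making $H$ almost regular\end{center}

Let $W=\{v\in V(H):d_F(v)\ge\theta\Delta\}$, so $|W|\le2m/\theta$. Color the edges of $H[W]$ greedily with distinct colors outside $C_0$.

Next treat each $w\in W$ in turn. It has as many uncolored edges as missing colors. We match the edges to the colors, allowing a color $c$ on $wv$ if $c$ is missing at $v$ and, when $c\in C_0$, the edge $wv$ is crossing. Each edge excludes at most $\theta\Delta+|W|+2r<0.1\Delta$ colors. By (A1), each color is allowed on at least $0.4\Delta$ edges. Hall's theorem therefore gives the matching, and we color the edges accordingly. Coloring a crossing edge does not change any $b_P(c)$, so (A5) still holds. Delete $W$ from $H$, from the clusters and from the blocks.

By (A1), each component has at least $0.08\Delta^2$ edges inside $A$, and at least as many inside $B$. Coloring one of its edges inside $A$ with $c$ lowers $b_P(c)$ by one, or by two if $P=P^*$. An edge inside $B$ has the opposite effect. For each $c\notin C_0$, color $O_\theta(1)$ such edges so that all $b_P(c)$ become zero. Choose them greedily, avoiding the $O_\theta(1)$ vertices that see $c$ or have already been used $\theta\Delta$ times for this purpose.

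Now $b_P(c)=0$ for all $P$ and $c$, each color appears on $O_\theta(1)$ edges, and
\begin{equation}\label{eq:5}
\delta(H)\ge(1-3\theta)\Delta,\qquad\sum_{v\in V(H)}(\Delta-d_H(v))=O_\theta(\Delta).
\end{equation}
Properties (A1) and (A2) hold for the current graph with $O(\theta)$ in place of $\theta$. By (P2), property (A3) holds with $2\beta'$ in place of $3\beta'$. Every half has at least $\beta\Delta/3$ vertices, and the halves of a cluster differ in size by $O_\theta(1)$.

\begin{center}Step 3: Reserving a bipartite subgraph\end{center}

We put weights on the crossing edges of $H$. Marked edges get weight $1$. The unmarked edges of $E_H(X\cap A,Y\cap B)$ get a common weight, chosen so that this whole set has weight $\gamma e_H(X,Y)/2$. By (A2), the common weight is $\gamma/(1-\gamma)+O(\theta)$. By (A1), each vertex $v$ has weighted degree $x(v)=\gamma\Delta+O(\theta\Delta)$. The weighted degrees in either half of $X$ sum to $\frac\gamma2\sum_{v\in X}d_H(v)$. By \eqref{eq:5}, their average in each half is therefore $r+O_\theta(1)$.

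For every half $Y$ and all $u,v\in Y$ with $x(u)>x(v)$, divide the amount $(x(u)-x(v))/|Y|$ equally among the unmarked crossing $8$-paths from $u$ to $v$. Along each path alternately subtract and add its share, starting at $u$. After all these changes are made simultaneously, each vertex has the average weighted degree of its half. By (P1), the weight of an edge changes by at most
\[
8\Delta^7\cdot\frac{O(\theta\Delta)}{(\beta\Delta/3)(2\beta'\Delta^7)}=O(\theta),
\]
so all weights stay between $0$ and $1$. By the integrality of flows, we can round each weight up or down so that every degree changes by less than one. We obtain a spanning subgraph $R_0$ of crossing edges that contains all marked crossing edges and has all degrees $r\pm\kappa$, for an integer $\kappa=O_\theta(1)$.

By Theorem~\ref{thm:classic}, $R_0$ splits into $r+\kappa$ matchings, each omitting $O_\theta(1)$ vertices. Each vertex is omitted by at most $2\kappa$ of them. Give each edge of $E_{R_0}(X\cap A,Y\cap B)$ the cost $1/|E_{R_0}(X\cap A,Y\cap B)|$. The $s$ cheapest matchings have total cost at most $q^2s/r\le1/2$. Call them \emph{spare}, and let $R$ be $R_0$ without them.

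All degrees of $R$ are $r-s+O_\theta(1)$. By (A2) and the cost bound, $e_R(X\cap A,Y\cap B)\ge\gamma L\Delta/10$ whenever $E_H(X,Y)\ne\emptyset$. By (P2), any two vertices in a half are joined by at least $\beta'\Delta^7$ of the $8$-paths of $R$. For a block $P$, put $D_P=(P\cap A)\cup(P^*\cap B)$. No edge of $R$ leaves $D_P$.

\begin{CLA}\label{cla}
If $U\subseteq D_P$ and $e_R(U,D_P\setminus U)\le\sqrt L\,\Delta$, then $|U|\le L$ or $|D_P\setminus U|\le L$.
\end{CLA}

\begin{proof}
Let $Y\subseteq D_P$ be a half. Every $8$-path of $R$ from $Y\cap U$ to $Y\setminus U$ uses an edge of the cut. So (P1) gives $\beta'|Y\cap U||Y\setminus U|\le8\sqrt L\,\Delta$, and one of these two sets has size $O(\sqrt L)$. Hence $U$ differs in $O(\sqrt L)$ vertices from a union $U'\subseteq D_P$ of halves. Only $O(\sqrt L\,\Delta)<\gamma L\Delta/10$ edges of $R$ leave $U'$, and therefore none does.

In the original graph $H$, any two vertices of $P$ are joined by an even walk, and any vertex of $P$ is joined to any vertex of $P^*$ by an odd walk. If such a walk visits the clusters $X_0,X_1,X_2,\dots$, then $R$ has edges between consecutive members of $X_0\cap A,X_1\cap B,X_2\cap A,\dots$. So $U'=\emptyset$ or $U'=D_P$.
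\end{proof}

\begin{center}Step 4: Completing the colors outside $C_0$\end{center}

By Theorem~\ref{thm:classic} and \eqref{eq:5}, the graph $H-E(R_0)$ splits into $\Delta-r+\kappa+1$ matchings, each omitting $O_\theta(1)$ vertices. Each vertex is omitted by at most $4\theta\Delta$ of them. For each component, select the $100\lambda_1$ matchings with the most edges inside $A$ in that component. They contain at least $8\lambda_1\Delta$ such edges. Let $t\le100q\lambda_1$ be the total number of selected matchings, and let $R_1$ be their union with $R$.

We check that $R_1$ is $\lambda_1$-linked. Let $S\subseteq P$ and $T\subseteq P^*$ satisfy
\begin{equation}\label{eq:6}
e_{R_1}(S,P^*\setminus T)+e_{R_1}(P\setminus S,T)\le\lambda_1\Delta .
\end{equation}
Claim~\ref{cla} applies to $(S\cap A)\cup(T\cap B)\subseteq D_P$ and to $(T\cap A)\cup(S\cap B)\subseteq D_{P^*}$. If both sets have at most $L$ vertices, or both omit at most $L$ vertices, we are done. Otherwise, apart from at most $2L$ exceptional vertices, either $S$ contains $P\cap A$ and $T$ avoids $A$, or $T$ contains $P^*\cap A$ and $S$ avoids $A$. The left side of \eqref{eq:6} then counts all but at most $2Lt$ of the selected edges inside $A$ in this component. Since $8\lambda_1\Delta-2Lt>\lambda_1\Delta$, this is a contradiction.

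For $d=\Delta(R)+t$, all degrees of $R_1$ lie between $d/2$ and $d$, and
\[
\sum_v(d-d_{R_1}(v))=O_\theta(\Delta)+O_\theta(t)\le M_1\Delta.
\]
Let $k=\Delta-r+\kappa+1-t$, and choose a set $C_1$ of $k$ colors that includes all colors outside $C_0$. Apply Lemma~\ref{lem:repair} to $R_1$, the $k$ unselected matchings, and the sets $U_c$ with $c\in C_1$, using $(\lambda,M,\zeta,\alpha)=(\lambda_1,M_1,7\theta,\gamma/2)$. Color the resulting matching on $U_c$ with $c$. Every color of $C_1$ is now present at every vertex of $H$.

\begin{center}Step 5: Coloring the remaining edges inside $A$ and $B$\end{center}

The spare matchings are still uncolored. The uncolored edges that are not crossing lie in the selected matchings or in the symmetric difference given by Lemma~\ref{lem:repair}. So there are $O(\lambda_1\Delta)$ of them, and at most $36\theta\Delta$ at each vertex. Since all $b_P(c)$ are zero,
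\[
\sum_{v\in P\cap A}d_H(v)=\sum_c|U_c\cap P\cap A|=\sum_c|U_c\cap P^*\cap B|=\sum_{v\in P^*\cap B}d_H(v).
\]
Crossing edges contribute equally to the two sides. Thus each component has equally many uncolored edges inside $A$ and inside $B$. Arrange them in pairs, each consisting of one edge of either kind from the same component.

Choose a set $C_2\subseteq C_0\setminus C_1$ of $s$ colors. For each pair in turn, color both edges with a color of $C_2$ that is missing at all four ends and has been used on fewer than $M_2/10$ pairs. At most $4\cdot39\theta\Delta+O(\lambda_1\Delta/M_2)<s$ colors are excluded, so this is possible. All $b_P(c)$ remain zero, and all uncolored edges are now crossing.

Consider the block system that pairs $P\cap A$ with $P^*\cap B$ for every $P$. The sets $U_c$ are balanced in this system. For $c\in C_2$, each of them omits at most $M_2$ vertices, and each vertex is omitted by at most $39\theta\Delta$ of them. The uncolored part $R_2$ of $R$ lacks at most $\lambda_1\Delta$ edges of $R$, and at most $35\theta\Delta$ at any vertex. As $\lambda_1+\lambda_2\le\sqrt L$, Claim~\ref{cla} shows that $R_2$ is $\lambda_2$-linked in the new system.

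Apply Lemma~\ref{lem:repair} to $R_2$, the $s$ spare matchings, and the sets $U_c$ with $c\in C_2$, using $d=\Delta(R)$ and $(\lambda,M,\zeta,\alpha)=(\lambda_2,M_2,40\theta,\gamma/2)$. After coloring the resulting matchings, every color of $C_1\cup C_2$ is present at every vertex of $H$.

\begin{center}Step 6: Recoloring a bipartite graph\end{center}

Let $C_3=[1,\Delta]\setminus(C_1\cup C_2)$, a subset of $C_0$. Consider the graph formed by the uncolored edges and the edges with colors in $C_3$. All its edges are crossing, by Step~5 and (A5). Each vertex of $H$ has degree exactly $|C_3|$ in it. Every other vertex has degree at most $|C_3|$, since all its edges are properly colored. By Theorem~\ref{thm:classic}, we can recolor this graph with the colors of $C_3$. This gives an edge $\Delta$-coloring of $H\cup F$.

Finally, we check the running time. The function $\Psi-\Phi$ in Step~1 expands into polynomially many terms, with an absolute exponent, each depending on a bounded number of coins. So the method of conditional expectations finds a suitable outcome. The other steps use greedy choices, enumeration of $8$-paths, bipartite matchings and flows, Theorem~\ref{thm:classic}, and the procedure in the proof of Lemma~\ref{lem:repair}. Each takes polynomial time with an absolute exponent. \qed

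\end{document}
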